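\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{On Nonlinear Stability of the Magnetic Rayleigh--Taylor Problem in an Arbitrary Smooth Bounded Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider an incompressible viscous magnetohydrodynamic fluid without resistivity in a smooth bounded three-dimensional domain with non-slip walls. No condition is imposed on the shape or the topology of the domain. We prove that small frozen-in perturbations of a uniform magnetic field give global strong solutions which return to equilibrium. For a homogeneous fluid this holds for every non-zero field, which answers, for such perturbations, a question of Jiang and Jiang. For a stratified fluid, a strong field of any direction inhibits the Rayleigh--Taylor instability nonlinearly, and for a vertical field the linear critical number is the exact nonlinear threshold. The main step is a decay estimate for the linearized energy in thin tubes along the field lines. Its exponent is strictly larger than the critical value $1/2$, however the lines graze the wall.
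\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary. A nonhomogeneous, incompressible, viscous and perfectly conducting fluid in $\Omega$ obeys the magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\rho_t+v\cdot\nabla\rho=0,\\
\rho(v_t+v\cdot\nabla v)+\nabla P=\mu\Delta v+\lambda_0M\cdot\nabla M-\rho ge_3,\\
M_t+v\cdot\nabla M=M\cdot\nabla v,\\
\dv v=\dv M=0,\qquad v|_{\p\Omega}=0.
\end{array}\right.
\end{equation}
Here $\rho,v,M,P$ are the density, velocity, magnetic field and total pressure, $\mu,\lambda_0>0$ and $g\ge0$. A smooth positive profile $\bar\rho(x_3)$ and a constant field $\bar M=me$, with $|e|=1$, give an equilibrium $(\bar\rho,0,\bar M)$. If $g\bar\rho'>0$ somewhere, it is exposed to the Rayleigh--Taylor (RT) instability.

We call a state \emph{frozen-in} if $\rho\circ\zeta=\bar\rho$ and $M\circ\zeta=m\p_e\zeta$ for a volume-preserving diffeomorphism $\zeta=x+\eta$ which fixes $\p\Omega$ pointwise. This class is preserved by \eqref{mhd}, and it contains all perturbations of the velocity alone. Put $u=v\circ\zeta$, $\A=(\nabla\zeta)^{-\mathrm T}$ and $\nabla_\A=\A\nabla$, and define $\dv_\A$, $\curl_\A$, $\Delta_\A$ accordingly. For frozen-in states, \eqref{mhd} becomes (see \cite{JJ19})
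\begin{equation}\label{lag}
\left\{\begin{array}{l}
\eta_t=u,\qquad \det(I+\nabla\eta)=1,\qquad \eta|_{\p\Omega}=0,\\
\bar\rho u_t-\mu\Delta_\A u+\nabla_\A q=\lambda_0m^2\p_e^2\eta+g\big(\bar\rho(x_3+\eta_3)-\bar\rho(x_3)\big)e_3,\\
(\eta,u)|_{t=0}=(\eta_0,u_0).
\end{array}\right.
\end{equation}

The linear theory of the magnetic RT problem goes back to Kruskal and Schwarzschild \cite{KS}; see also \cite{Ch}. For bounded domains and $e=e_1$ or $e_3$, Jiang and Jiang \cite{JJ15} proved that the linearized problem is unstable for $|m|<m_{\rm C}^e$ and stable for $|m|>m_{\rm C}^e$, where
\[
(m_{\rm C}^e)^2=\sup_{0\ne w\in V}\frac{\big(g\int\bar\rho'|w_3|^2\big)_+}{\lambda_0\int|\p_ew|^2},\qquad V=\{w\in H^1_0(\Omega):\dv w=0\}.
\]
They left nonlinear stability open. They also pointed out \cite[Remark 2.5]{JJ15} that global existence for small data in a bounded domain was unknown even for constant density and $g=0$.

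Global solutions near a uniform field are now known in the whole space \cite{LXZ,AZ}, on the torus under symmetry \cite{PZZ}, and in strips and slabs \cite{RXZ,TW}. Nonlinear inhibition of the RT instability has been proved in slabs, for a transversal field in \cite{JJ18,W} and for a parallel field in two dimensions with slip walls in \cite{JJZ}. Recent work includes sheared fields in two dimensions \cite{CHZ} and micropolar fluids in strips \cite{Zh}. In these papers the walls are flat or absent, so one can differentiate along them without disturbing $\p_e$. This gives fast decay of smooth solutions.

In a bounded domain the field is necessarily tangent to the wall somewhere. If the domain is not convex, field lines may graze the wall from inside, possibly infinitely often. Shear layers then appear along them, as in flows at large Hartmann number \cite{Al}, and smoothness of the data cannot be expected to improve the decay.

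The aim of this article is to prove nonlinear stability in every smooth bounded domain. Section \ref{s2} states the results. Section \ref{s3} proves the linear decay estimate in tubes, and Section \ref{s4} proves nonlinear stability. Section \ref{s5} shows that the threshold for a vertical field is sharp.

\section{Main results}\label{s2}

\subsection{Nonlinear stability}

\begin{thm}\label{main}
Let $\Omega\subset\R^3$ be any bounded domain with $C^\infty$ boundary. There is $C_*=C_*(\Omega,e)$ with the following property. Assume that
\[
\text{\rm(a)}\ \ e=e_3\ \text{ and }\ |m|>m_{\rm C}^{e_3},\qquad\text{or}\qquad
\text{\rm(b)}\ \ \lambda_0m^2>C_*\,g\|\bar\rho'\|_{L^\infty(\Omega)}.
\]
Then there are $p\in(5,\infty)$ and $\vartheta,\epsilon_0,C>0$ such that the following holds. Let $\eta_0,u_0\in W^{2,p}$ vanish on $\p\Omega$, with $\det(I+\nabla\eta_0)=1$, $\dv_{\A(0)}u_0=0$ and $\epsilon:=\|(\eta_0,u_0)\|_{W^{2,p}}\le\epsilon_0$. Then \eqref{lag} has a unique global solution with $u\in L^p_{\rm loc}([0,\infty);W^{2,p})$ and $u_t,\nabla q\in L^p_{\rm loc}([0,\infty);L^p)$. For all $t\ge0$,
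\begin{equation}\label{decay}
\|\nabla\eta\|_{L^\infty}+(1+t)^{\frac12}\|(\eta,\p_e\eta)\|_{L^\infty}+(1+t)\|\nabla u\|_{L^\infty}\le C\epsilon(1+t)^{-\vartheta}.
\end{equation}
In particular $(\rho,v,M)\to(\bar\rho,0,\bar M)$ uniformly, and $\nabla v\in L^1(0,\infty;L^\infty)$.
\end{thm}

\begin{rem}
If $\bar\rho$ is constant or $g=0$, then (b) holds for every $m\ne0$. This is the situation singled out in \cite[Remark 2.5]{JJ15}. Condition (a) is sharp by Proposition \ref{sharp}.
\end{rem}

\begin{rem}
As in \cite{JJ18,W}, the perturbations are frozen-in. We make no claim about other perturbations of $\rho$ and $M$. For a non-vertical field we do not claim stability all the way down to $m_{\rm C}^e$.
\end{rem}

\subsection{Decay in tubes}

Until Section \ref{s5} we rotate the axes so that $e=e_1$, write $x=(x_1,y)$ with $y\in\R^2$, and measure time in units of $\mu/(\lambda_0m^2)$. The momentum equation becomes
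\begin{equation}\label{eq}
\rho u_t-\Delta_\A u+\nabla_\A q=\p_1^2\eta+G(\eta),\qquad G(\eta)=K\eta+O(|\eta|^2).
\end{equation}
Now $\rho(x)>0$ is a given smooth function, and $K(x)$ is a smooth symmetric matrix. In case (a) we have $Kv=\kappa(x_1)v_1e_1$ with $\kappa=g\bar\rho'/(\lambda_0m^2)$, and
\begin{equation}\label{sub}
\int\kappa|f|^2\le(1-c_0)\int|\p_1f|^2\quad\text{for all scalar }f\in H^1_0(\Omega),\ \text{ with }c_0>0.
\end{equation}
Indeed, for real $f\in C_c^\infty(\Omega)$ insert $w=N^{-1}(\p_2,-\p_1,0)(f\sin Nx_2)$ in the definition of the critical number, and let $N\to\infty$. In case (b) we have $|K|\le1/C_*$, and we put $\kappa=0$.

Functions on $\Omega$ are extended by zero. We fix $d\in C^\infty(\R^3)$ which is positive in $\Omega$, negative outside $\bar\Omega$, constant near infinity, and equal to the signed distance near $\p\Omega$. We put $n=\nabla d$. For $\lambda\neq0$ with $|\arg\lambda|\le3\pi/4$, let
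\[
\Lambda=|\lambda|^{1/2},\qquad\Lambda_1=\min(\Lambda,1),\qquad\nabla_\Lambda v=(\p_1v,\Lambda\nabla v),\qquad E(U)=\int_U|\nabla_\Lambda v|^2,
\]
\[
a_\lambda(v,w)=\int\lambda\nabla v:\nabla\bar w+\p_1v\cdot\p_1\bar w-\kappa v_1\bar w_1 .
\]
By \eqref{sub}, $|a_\lambda(v,v)|\gtrsim\|\nabla_\Lambda v\|_{L^2}^2$ on $H^1_0$. We call $v\in V$ a \emph{solution in} an open set $U\subset\R^3$ if $a_\lambda(v,w)=0$ for all $w\in V$ with compact support in $U$. Finally, $\Pi_r=\R\times B_r(y_0)$ denotes a tube with arbitrary axis.

\begin{thm}\label{tube}
Assume \eqref{sub}, and let $v$ be a solution in $\Pi_R$. The following hold with constants independent of $\lambda$ and $y_0$.
\begin{itemize}
\item[(1)] There is $\alpha_0=\alpha_0(\Omega)\in(\frac12,\frac23)$ such that $E(\Pi_r)\le C(r/R)^{2\alpha_0}E(\Pi_R)$ for $\Lambda\le r\le R\le1$.
\item[(2)] If $\kappa=0$ and $\sigma>0$, then $E(\Pi_r)\le C_\sigma\Lambda_1^{-\sigma}(r/R)^{2-\sigma}E(\Pi_R)$ for $r\le R\le\Lambda_1$.
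\end{itemize}
\end{thm}

Let us explain the role of the exponents. At time $t$ the relevant value is $\Lambda\approx h=t^{-1/2}$, and the shear layers have thickness $h$. Inside a layer the wall looks like a slit, and at its tip the gradient is amplified by $h^{-1/2}$. Assertion (2) says that nothing essentially worse occurs. Together with (1), it leads to $\|\nabla u\|_{L^\infty}\ls t^{-1}h^{\alpha_0-1/2}$, up to a small loss. This is integrable precisely because $\alpha_0>1/2$.

To prove (1) we magnify the cross-section of the tube. Each point of tangency becomes a half-plane screen, and the exponent $1/2$ comes from the fact that two closed half-circles always meet.

Several tools are borrowed. Inward translations are used as by Savar\'e \cite{Sa}, defects of compactness in the spirit of \cite{Ge}, and the counting of bad scales as in \cite{CN}. Replacing a smooth function by a polynomial at a given resolution follows Yomdin \cite{Yo}. Lemma \ref{ops} combines ideas from \cite{CM} and from the theory of vortex patches \cite{Che}.

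\section{Proof of Theorem \ref{tube}}\label{s3}

\subsection{Blow-up sequences}

Consider solutions $v_n$ with parameters $\lambda_n$, in coordinates $x_1=a_n+\ell_nX$ and $y=y_n+r_nY$, where $Y=(Y_2,Y_3)$ and $(a_n,y_n)$ converges. Assume that $v_n$ is a solution in $Q$, in one of two regimes:
\begin{itemize}
\item[(I)] $a_n=0$, $\ell_n=1$, $r_n\to0$, $\Lambda_n/r_n\to0$; here $Q=\R\times B_1$ and $Q_\theta=\R\times B_\theta$.
\item[(II)] $\kappa=0$, $\ell_n\to0$, $\Lambda_n\to0$, $r_n=\Lambda_n\ell_n$; here $Q=(-1,1)\times B_1$ and $Q_\theta=(-\frac18,\frac18)\times B_\theta$.
\end{itemize}
We pass to subsequences freely. Let $Q'=\frac12Q$, let $\Omega_n$ be the rescaled domain, and let $\mathcal O$ be the Kuratowski limit of the closed sets $\R^3\setminus\Omega_n$. Its slices are denoted by $\mathcal O(X)$.

Put $\varepsilon_n=r_n/\ell_n\to0$ and $\omega_n=\lambda_n/\varepsilon_n^2\to\omega$. Thus $\omega=0$ in (I) and $|\omega|=1$ in (II). The fields $v_n$ are divergence-free for $\nabla^n=(\varepsilon_n\p_X,\nabla_Y)$, and the form is a multiple of
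\[
\mathfrak a_n(v,w)=\int(1+\lambda_n)\p_Xv\cdot\p_X\bar w+\omega_n\nabla_Yv:\nabla_Y\bar w-\kappa v_1\bar w_1 .
\]
Let $e_n(v)=|\p_Xv|^2+|\omega_n||\nabla_Yv|^2$ and $\curl_n=\nabla^n\times$. Their formal limits are $\mathfrak a$, $e(v)$ and $\curl_0=(0,\nabla_Y)\times$.

Normalize $\int_Qe_n(v_n)=1$. We may assume that $v_n$ is bounded in $L^2(Q)$. In (I) this is Poincar\'e's inequality in $X$. In (II), if $Q'\not\subset\Omega_n$, then $v_n$ vanishes on a disc of fixed radius in some slice of $Q$; otherwise we subtract a constant. All test functions will be supported in $Q'$.

Let $v=(v_1,v')$ be the weak limit. It satisfies $\dv_Yv'=0$ and lies in $\mathcal H=\{f\in L^2(Q):\int_Q e(f)<\infty\}$. Elements of $\mathcal H$ are continuous in $X$ with values in $L^2$. We say that $f\in\mathcal H$ \emph{vanishes on $\mathcal O$} if, within $Q'$, $f(X,\cdot)=0$ a.e.\ on $\mathcal O(X)$ for every $X$.

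For $z=(z_1,z')\in\R^3$ put
\[
\tau_zf=f(X-\varepsilon_nz_1,Y-z'),\qquad\Delta_z=\tau_z-1,\qquad A_z=\int_0^1\tau_{tz}\,dt,\qquad\varphi*f=\int\varphi(z)\tau_zf\,dz.
\]
For each $\varsigma\in(0,1)$ there are a finite smooth partition $\sum\chi_j(X)^2=1$ and unit vectors $n_j$ such that, for large $n$,
\begin{equation}\label{cone}
f=0\text{ off }\Omega_n,\quad|z|\le1,\quad z\cdot n_j\ge\varsigma|z|\quad\Longrightarrow\quad\chi_j\tau_zf=0\text{ on }Q\setminus\Omega_n .
\end{equation}
In (I), take the mesh of order $\varsigma$ over the projection of $\bar\Omega$. Let $n_j$ be the inner normal at a point where the limit axis meets $\p\Omega$ over $\operatorname{supp}\chi_j$, and let it be arbitrary if there is no such point. In (II) one function $\chi_1=1$ suffices. We take $\varsigma=1/4$ unless stated otherwise.

Fix a probability density $\varphi\in C_c^\infty(\{|z|<\frac12\})$. Put $\varphi^j_\delta=\delta^{-3}\varphi(z/\delta-n_j)$ and $\bar\varphi^j_\delta=\int\varphi^j_\delta\,dz_1$; the latter acts in $Y$. If $W$ is divergence-free, then so is
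\begin{equation}\label{test}
\curl_n(\psi\,z\times A_zW)=\psi\Delta_zW+\nabla^n\psi\times(z\times A_zW).
\end{equation}
The same identity holds for $\curl_0$ when $z_1=0$.

\begin{lem}\label{limit}
The limit $v$ vanishes on $\mathcal O$. If $\Psi\in\mathcal H$ has compact support in $Q'$ and vanishes on $\mathcal O$, then $\Psi$ is an $\mathcal H$-limit of functions in $C_c^\infty(Q'\setminus\mathcal O)$. If also $\curl_0\Psi\in\mathcal H$, then $\mathfrak a(v,\curl_0\Psi)=0$.
\end{lem}
\begin{proof}
The functions $\chi_j\varphi^j_\delta*v_n$ vanish on $Q'\setminus\Omega_n$ and converge uniformly on $Q'$ to $\chi_j\bar\varphi^j_\delta*v$. Letting $\delta\to0$ gives the first claim.

For $\Psi\in C_c^\infty(Q'\setminus\mathcal O)$, the field $\curl_n\Psi$ is a test function for large $n$, which gives the equation. For general $\Psi$, note that $\mathcal O(X)$ is invariant under the shifts $-z'$ allowed in \eqref{cone}. So $\chi_j^2\bar\varphi^j_\delta*\Psi$ is a continuous $H^1$ function which vanishes on $\mathcal O+(\{0\}\times\bar B_{c\delta})$. It is therefore an $H^1$-limit of smooth functions supported off this set. After a further mollification in $Y$ at a scale below $c\delta$, all $Y$-derivatives converge as well. Since $\curl_0$ commutes with $\chi_j$ and with convolutions, it remains to sum over $j$ and let the scales tend to zero.
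\end{proof}

The energy need not converge, because $v_n$ may oscillate in $X$. The next lemma shows that the oscillating part is spread across the tube.

\begin{lem}\label{defect}
For small $\theta$, with an absolute constant $C$,
\[
\limsup_{n\to\infty}\int_{Q_\theta}e_n(v_n)\le2\int_{Q_\theta}e(v)+C\theta^2|\log\theta|^4 .
\]
\end{lem}
\begin{proof}
Here $o(1)$ denotes a quantity which tends to zero when $n\to\infty$ and then $\delta\to0$. Cut-offs $\phi$ are real and supported in $Q'$; in (I) they depend on $Y$ only.

\emph{Step 1: no energy escapes to high frequencies of $\nabla^n$.} Let $J=\sum\chi_j^2\varphi^j_\delta*$ and $g_n=v_n-Jv_n$. Take $W=v_n$ and $\psi=\chi_j^2\phi^2$ in \eqref{test}, average against $\varphi^j_\delta(z)$, and sum over $j$. By \eqref{cone} the result is a test function. Hence $\mathfrak a_n(v_n,\phi^2g_n)=O(\delta)$.

Let $W_n$ be one of $v_n$, $\p_Xv_n$, $|\omega_n|^{1/2}\nabla_Yv_n$, restricted to $Q$. The images of $|\hat W_n|^2d\xi$ under $\xi\mapsto(\varepsilon_n\xi_1,\xi')$ converge vaguely to a finite measure. By dominated convergence, $\|b(-i\delta\nabla^n)W_n\|_{L^2}=o(1)$ for each Schwartz function $b$ with $b(0)=0$.

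Smooth factors commute with $\varphi_\delta^j*$ up to $O(\delta)$, and $\sum(\chi_j^2)'=0$. Thus, up to $O(\delta)$, every term of $\mathfrak a_n(Jv_n,\phi^2g_n)$ contains such a multiplier, with $b=\hat\varphi_1^j(1-\overline{\hat\varphi^k_1})$ or $b=\hat\varphi^j_1-\hat\varphi^1_1$. We conclude that $\mathfrak a_n(g_n,\phi^2g_n)=o(1)$.

This differs from $\mathfrak a_n(\phi g_n,\phi g_n)$ by $o(1)$. Indeed, in (I) we have $\p_X\phi=0$ and $\omega_n\to0$, and in (II) we have $\|g_n\|_{L^2(Q')}=O(\delta)$. Coercivity now gives
\[
\int|\phi g_n|^2+e_n(\phi g_n)=o(1).
\]
For fixed $\delta$, the function $Jv_n$ and its $\nabla^n$-derivatives are bounded in $H^1(Q')$. Therefore $v_n\to v$ and $|\omega_n|^{1/2}\nabla_Yv_n\to|\omega|^{1/2}\nabla_Yv$ strongly in $L^2_{\rm loc}(Q')$. Moreover $U_n=\p_X(v_n-v)$ satisfies
\begin{equation}\label{equi}
\sup_{|z|\le2\delta}\|\phi\Delta_zU_n\|_{L^2}=o(1).
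\end{equation}

\emph{Step 2: translation inequalities.} Now use the partition with $\varsigma=\delta/2$. Choose orthonormal vectors $f_j,f_j'\perp e_1$ with $f_j\cdot n_j\ge0$ and $f_j'\cdot n_j=0$. Let $z=sf_j$ or $z=sf'_j$, and let $z''=s'f'_j$, where $s\ge0$ and $|s'|$ are small.

Take $W=\tau_{z''}\varphi^j_\delta*v_n$ and $\psi=\chi_j^2\phi$ in \eqref{test}. By \eqref{cone} this gives a test function $w_n$. It converges strongly in $L^2$, together with its $Y$-derivatives, to a field $w$, and $\mathfrak a(v,w)=0$ by Lemma \ref{limit}. Put $L_zW=\phi\Delta_zW+\nabla_Y\phi\times(z\times A_zW)$. Then
\[
\p_X(w_n-w)-\chi_j^2L_z\tau_{z''}\varphi^j_\delta*U_n\to0\quad\text{in }L^2.
\]
Subtracting the equations for $v_n$ and $v$, we get $\int\chi_j^2U_n\cdot\overline{L_z\tau_{z''}\varphi^j_\delta*U_n}\to0$.

Sum over $j$. Since $\varphi^j_\delta\ls\delta^{-3}1_{\{|z|\le2\delta\}}$, \eqref{equi} allows us to remove the mollifiers, with an error $o(1)$ independent of the partition. The same holds with $\phi$ replaced by its translates along $f_j'$. Consequently
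\[
\sum_j\int\chi_j^2W\cdot\overline{L_zW}=o(1)\qquad\text{for }W=U_n\text{ and for }W=\Delta_{z''}U_n .
\]
Since $2\operatorname{Re}W\cdot\overline{\Delta_zW}=\Delta_z|W|^2-|\Delta_zW|^2$, we obtain
\[
\sum_j\int\chi_j^2\phi|\Delta_zW|^2\le Cs\sum_j\int_{\operatorname{supp}\phi+B_s}\chi_j^2|W|^2+o(1).
\]

\emph{Step 3.} Let $\phi_0$ be a fixed cut-off, radial in $Y$ and equal to $1$ on $Q_\theta$. Consider the Hilbert-valued function $\mathcal U(Y)=\big((\chi_j\phi_0U_n)(\cdot,Y_2f_j+Y_3f_j')\big)_j$. Step 2, with nested cut-offs, gives in $L^2(dY)$
\[
\|\Delta_{se_2}\mathcal U\|^2+\|\Delta_{se_3}\mathcal U\|^2\ls|s|+o(1),\qquad\|\Delta_{se_2}\Delta_{s'e_3}\mathcal U\|^2\ls|ss'|+o(1).
\]
Decompose $\mathcal U$ dyadically in frequency in each of $Y_2,Y_3$, with one last piece for all frequencies above $1/\theta$. The piece with frequencies $(2^i,2^k)$ has norm $\ls2^{-(i+k)/2}+o(1)$. By Bernstein's inequality its norm on $B_\theta$ is $\ls\theta+o(1)$. There are $O(|\log\theta|^2)$ pieces, so $\limsup\|U_n\|_{L^2(Q_\theta)}\ls\theta|\log\theta|^2$.
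\end{proof}

\subsection{Wide tubes: proof of assertion (1)}

Let $I$ be a compact interval, so long that $d$ is constant for $x_1\notin I$. Put $S^\pm(r)=\{x_1\in I:d(x_1,y_0)\le\pm r\}$. For large $N$, call $r\le N^{-2}$ \emph{$N$-good} if, for both signs, the Hausdorff distance between $S^\pm(Nr)$ and $S^\pm(r/N)$ is at most $1/N$.

The sets $S^\pm(r)$ are monotone in $r$. So scales which fail the condition for one sign, and have disjoint ranges $[r/N,Nr]$, produce $1/N$-separated points of $I$. Hence a geometric sequence of scales contains only a bounded number of scales which are not $N$-good, uniformly in $y_0$.

Consider a sequence in regime (I) with $r_n$ $n$-good. Let $S^\pm=\lim S^\pm(r_n)$, $y_\infty=\lim y_n$ and $\nu(X)=\nabla_yd(X,y_\infty)$. If $X\in S^+\setminus S^-$, then $d(\cdot,y_\infty)$ has a local minimum $0$ at $X$, so $|\nu(X)|=1$. From the expansion
\[
d(X,y_n+r_nY)/r_n=d(X,y_n)/r_n+\nu(X)\cdot Y+o(1)
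\]
and goodness, we find
\[
\mathcal O(X)=\emptyset\ \text{ off }S^+,\qquad\mathcal O(X)=\{\nu(X)\cdot Y\le0\}\ \text{ on }S^+\setminus S^-,\qquad\mathcal O(X)=\R^2\ \text{ on }S^-
\]
for $X\in I$. Outside $I$ the limit $v$ is zero.

\begin{pro}\label{screens}
For such a limit, $\int_{Q_\theta}|\p_Xv|^2\le C\theta^{2\alpha_1}$. Here $\alpha_1\in(\frac12,\frac23]$ depends only on $\Omega$, and $C$ only on $\Omega$, $\kappa$ and $c_0$.
\end{pro}
\begin{proof}
\emph{The component $v_1$.} Let $W=1_{B_\theta}v_1e_1$, and let $\bar J=\sum\chi_j^2\bar\varphi^j_\delta*$ with $\delta=1/10$. Averaging the $\curl_0$ version of \eqref{test} with $\psi=\chi_j^2$, we see from Lemma \ref{limit} that $\mathfrak a(v,W-\bar JW)=0$. By the density statement of that lemma, \eqref{sub} holds for $W$. Young's inequality in $Y$ then gives
\[
c_0\|\p_XW\|_{L^2}^2\le\mathfrak a(W,W)=\mathfrak a(v,\bar JW)\ls\theta\|\p_XW\|_{L^2}.
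\]
So $v_1$ contributes $O(\theta^2)$.

\emph{Splitting of $v'$.} Let $B=B_{1/2}$, and call the components of $I\setminus S^+$ \emph{gaps}. Write $v'=v^0+v^1$, where $v^1=v'$ on $S^+$ and $v^1$ is affine in $X$ on each gap. On a gap the equation says that the $Y$-curl of $\p_Xv'$ does not depend on $X$. Thus $\p_Xv^0$ is curl-free and divergence-free in $B$. It is harmonic in $Y$, and contributes $O(\theta^2)$.

Write $v^1=\nabla_Y^\perp\psi$, with $\psi(X,\cdot)=0$ on $\mathcal O(X)$ for $X\in S^+$, and with $\psi$ affine on the gaps. For $a<a'$ in $S^+$, the slices $\mathcal O(a)$ and $\mathcal O(a')$ share a ray. Hence $\|\psi(a')-\psi(a)\|_{H^1(B)}\ls\int_a^{a'}\|\p_Xv'\|_{L^2(B)}$. It follows that $f=\p_X\psi\in L^2(I;H^1(B))$.

The function $f$ is constant in $X$ on each gap, while $\p_Xv^0$ has mean zero there and vanishes a.e.\ on $S^+$. So Lemma \ref{limit} with $\Psi=\phi(|Y|)\psi e_1$ gives $\int\nabla_Yf\cdot\nabla_Y(\phi\bar f)=0$. Therefore, for a.e.\ $t<1/2$,
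\begin{equation}\label{freq}
\Phi(t):=\int_I\int_{B_t}|\nabla_Yf|^2=\operatorname{Re}\int_I\int_{\p B_t}\bar f\,\p_{|Y|}f .
\end{equation}

\emph{An inequality on circles.} For a.e.\ $X\in S^+$, the function $f(X)$ is a limit of difference quotients of $\psi$ within $S^+$, so it vanishes on a half-disc. On a gap $(a,a')$, it vanishes on $\mathcal O(a)\cap\mathcal O(a')$. Call the gap \emph{exceptional} if this sector has opening less than $\pi/2$. Since $\nu$ is Lipschitz, exceptional gaps have length at least $c(\Omega)$. In particular their number is bounded.

Fix a generic circle $\p B_t$. Let $\|\cdot\|$ be the $L^2$ norm in the angle, and let a prime denote the angular derivative. Put $D(X)=4\|f'\|^2-\|f\|^2$. Outside the exceptional gaps, $f$ vanishes on an arc of length $\pi/2$. There $\|f\|^2\le\frac94\|f'\|^2$, and so $D\ge\frac74\|f'\|^2$.

On an exceptional gap $(a,a')$, $f$ still vanishes at a point, which we take as the origin of the angle $\vartheta\in(0,2\pi)$. Expanding $f$ in the functions $\sin(k\vartheta/2)$, we get $D\ge3\|(f-c\sin\frac\vartheta2)'\|^2$ for some constant $c$. On the half-circle in $\mathcal O(a')$ we have
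\[
(a'-a)f=-\psi(a)=-\int_{X<a}f\,dX.
\]
This controls $c$, and gives $\|f'\|^2\ls D+\int_{X<a}\|f'\|^2dX$ on the gap.

Going through the exceptional gaps from left to right, we obtain $\int_I\|f'\|^2\le C(\Omega)\int_ID$. That is,
\[
\int_I\|f\|^2\le\alpha_1^{-2}\int_I\|f'\|^2\qquad\text{with }\alpha_1>\tfrac12 .
\]
We may take $\alpha_1\le\frac23$. Now \eqref{freq} gives $\Phi\le t\Phi'/(2\alpha_1)$, and so $\Phi(\theta)\le(2\theta)^{2\alpha_1}\Phi(\frac12)$.
\end{proof}

Fix $\alpha_0\in(\frac12,\alpha_1)$, and then $\theta$ small. By Lemma \ref{defect}, Proposition \ref{screens} and an argument by contradiction, there is $N$ such that $E(\Pi_{\theta r})\le\theta^{2\alpha_0}E(\Pi_r)$ whenever $r$ is $N$-good and $r\ge N\Lambda$. Among the radii $\theta^kR\ge\Lambda$, only a bounded number violate these conditions. Iteration proves (1). \qed

\subsection{Narrow tubes: proof of assertion (2)}

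Fix an integer $k_0\ge\max(2,4/\sigma)$. For a point $x^*$ put $m_k=|\p_1^kd(x^*)|\,\ell^{k-1}/(k!\,\Lambda)$, $0\le k\le k_0$. Call $\ell$ \emph{$N$-good at $x^*$} in either of two cases:
\begin{itemize}
\item $\max_{k\ge2}m_k\le1/N$;
\item some $m_k$ exceeds $N$, and exceeds $N$ times each of the others.
\end{itemize}
If $\ell$ is not good, then some $m_k$ with $k\ge2$, or some $m_k/m_j$ with $j\ne k$, lies in $[1/N,N]$. These are multiples of non-zero powers of $\ell$. So a geometric sequence contains only a bounded number of scales which are not good, uniformly in $x^*$ and $\Lambda$.

Consider a sequence in regime (II) with $\ell_n\le\Lambda_n^{2/k_0}$. Assume that $\ell_n$ is $n$-good at a point of the axis with coordinate $X^*_n\to X^*$, where $|X_n^*|\le\frac14$. By Taylor's formula,
\[
d/r_n=P_n(X-X_n^*)+\nu_n\cdot Y+o(1),
\]
where $P_n$ is a polynomial whose coefficients have moduli $m_k$.

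Suppose that $Q'\not\subset\Omega_n$. In the first case of goodness, $P_n$ is affine up to $o(1)$, and $\mathcal O$ is a half-space or everything. In the second case, the dominant monomial decides the sign of $d$ for $X\ne X^*$. Again $\mathcal O$ is a half-space or everything, unless this monomial is even and positive. In that event $\mathcal O=\{X=X^*,\ \nu\cdot Y\le c\}$, with $c=-\lim\min P_n\le\infty$, the minimum being taken over the box. Here $|\nu|=1$, because $\p_1d$ vanishes somewhere on the axis of the box.

Thus, after a rotation of $Y$, we have $\mathcal O=\mathcal O_2\times\R$ in $Q'$. The set $\mathcal O_2$ in the $(X,Y_2)$-plane is empty, everything, a half-plane, or a slit $\{X=X^*,\ Y_2\le c\}$. It is invariant under decreasing $Y_2$.

\begin{pro}\label{slit}
For such a limit, $\int_{Q_\theta}|\nabla v|^2\le C_s\theta^{1+2s}$ for every $s<\frac12$.
\end{pro}
\begin{proof}
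All norms are taken on slightly shrinking boxes, and all bounds are uniform in $\mathcal O_2$ and $\omega$.

\emph{Smoothness in $Y_3$.} Let $W$ be a difference quotient of $v$ in $Y_3$. Average the $\curl_0$ version of \eqref{test}, with $\psi=\phi^4$, against a fixed smooth density supported in $\{z_1=0,\ z_2>0\}$. The result is $-\phi^4W$ plus terms containing operators of order $-1$ in $Y$ applied to $W$. The latter are bounded in $H^1$ by $\|v\|_{H^1}$. Lemma \ref{limit} therefore gives $\|\phi^2\nabla W\|_{L^2}\ls\|v\|_{H^1}$. By iteration, $\p_3^jv\in H^1$ for all $j$. In particular $\p_2v_2=-\p_3v_3\in H^1$, together with its $Y_3$-derivatives, so $v_2$ contributes $O(\theta^2)$.

\emph{Removal of the pressure.} Let $L=\p_X^2+\omega\Delta_Y$. Off $\mathcal O$ we have $\p_2Lv_1=0$ and $\p_2Lv_3=\p_3Lv_2$. Write $f=M_0f+M_1\p_2f$, where $M_0,M_1$ are convolutions in $Y_2$ whose kernels have bounded variation and use only slightly larger values of $Y_2$. Then $Lv_1=LM_0v_1$ and $Lv_3=L(M_0v_3+M_1\p_3v_2)$ off $\mathcal O$. The operators $\p_2M_i$ are bounded on $L^2$.

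Now cut off $v_1$ or $v_3$, and freeze $Y_3$. We get $f\in H^1(\R^2)$, vanishing on $\mathcal O_2$, with
\[
L_2f:=(\p_X^2+\omega\p_2^2-\omega)f=\dv F+F'\quad\text{off }\mathcal O_2,\qquad F,\ \p_2F,\ F'\in L^2(\R^2).
\]
It suffices to show that $\int_{|Y_2|<\theta}|\nabla f|^2\ls\theta^{2s}$.

\emph{The planar problem.} Let $f_0=L_2^{-1}(\dv F+F')$ in the whole plane. Then $f_0,\p_2f_0\in H^1$, so $\nabla f_0\in L^2(dX;L^\infty(dY_2))$, and $f_0$ contributes $O(\theta)$. These two properties also show that the trace of $f_0$ on any line is in $H^1$, uniformly.

The function $f_1=f-f_0$ solves $L_2f_1=0$ off $\mathcal O_2$, and equals $-f_0$ on $\mathcal O_2$. If $\mathcal O_2$ is a half-plane, the Fourier transform along its edge gives $f_1\in H^{3/2}$ in the complement. The zero extension of $\nabla f_1$ from there lies in $H^s(\R^2)$, which gives the claim.

For a slit, let $b$ be the trace of $f_1$ on $\{X=X^*\}$. Then $f_1=\exp(-\sqrt\omega\,|X-X^*|\langle D_2\rangle)b$, and $\langle D_2\rangle b=0$ on $(c,\infty)$. Factor $\langle D_2\rangle=(1-\p_2)^{1/2}(1+\p_2)^{1/2}$. It follows that $(1+\p_2)^{1/2}b$ is supported in $(-\infty,c]$. On the other hand $(1+\p_2)^{1/2}f(X^*,\cdot)\in L^2$ is supported in $[c,\infty)$. Hence
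\[
(1+\p_2)^{1/2}b=-1_{(-\infty,c)}(1+\p_2)^{1/2}f_0(X^*,\cdot)\in H^s .
\]
So $b\in H^{1/2+s}$ and $\nabla f_1\in L^2(dX;H^s)$, which again gives the claim.
\end{proof}

A \emph{box of length $\ell$} is a set $\{|x_1-a|<\ell\}\times B_{\Lambda\ell}(y_0)$. Its \emph{children} are the boxes of length $\theta\ell$ centred at the points of $\frac{\theta\ell}{16}\mathbb Z$ within distance $\ell/16$ of $a$. They lie in the unscaled $Q_\theta$ and have bounded overlap.

Fix $\theta$ small in terms of $\sigma$. By Lemma \ref{defect}, Proposition \ref{slit} and contradiction, there is $N$ with the following property. Let $\Lambda\le1/N$ and $\ell\le\ell_*:=\min(\Lambda^{2/k_0},1/N)$. If $\ell$ is $N$-good at some point of the axis within $\ell/4$ of the centre, then the total energy of the children is at most $\theta^{2-\sigma}$ times that of the box. For any other box the factor is bounded.

In a chain of descendants, the last centre lies within $\ell/8$ of the centre of each ancestor of length $\ell$. So each chain contains only a bounded number of boxes of the second kind. Cover $\Pi_R$ by boxes with closely spaced centres and sum over the trees. This gives $E(\Pi_r)\ls(r/R)^{2-\sigma}E(\Pi_R)$ for $R\le\Lambda\ell_*$. The range $\Lambda\ell_*\le R\le\Lambda$ costs a factor $\ell_*^{-2}\ls\Lambda^{-\sigma}$.

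If $\Lambda\ge1/N$, then $a_\lambda/\lambda$ is uniformly coercive on $H^1_0$. Classical local regularity for Stokes systems bounds $\sup|\nabla v|^2$ on a ball of radius $R/2$ by its mean on the double ball. Summing along the axis gives (2) with exponent $2$. \qed

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Function spaces}

Fix $\gamma\in(0,\alpha_0-\frac12)$, and put
\[
\alpha=\tfrac12+\gamma,\qquad\delta=\gamma/8,\qquad\beta=1-\delta,\qquad p=2/\delta .
\]
Let $Z$ range over the divergence-free fields $\curl(d\,e_j)$ and $\curl(d\,x_ie_j)$. They are tangent to $\p\Omega$, and they generate all smooth tangent fields. Thus $\nabla=n\,\p_n+O(Z)$, and $\nabla=O(Z)$ away from $\p\Omega$. For $0<h\le1$, let $w_h(r)=\min(r^\alpha,h^{\alpha-\beta}r^\beta)$ and $\mathfrak m=h^{1-\gamma+\delta}$. Define spaces $\mathcal Y_h$ and $\mathcal X_h$ of functions on $\Omega$ by the norms
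\[
|f|_h=\sup_{y_0,\ r\le1}\frac{\|f\|_{L^2(\Pi_r)}}{w_h(r)},\qquad\|f\|_h=|f|_h+h|Zf|_h+\mathfrak m\|f\|_{L^\infty}.
\]
These norms increase with $h$, and are equivalent for comparable $h$. We have $\|f\|_{L^2}\ls|f|_h\ls\|f\|_{L^p}$, and $|f|_h\ls\|f\|_{H^1}$ on $H^1_0$. Integration in $x_1$ is bounded on $\mathcal Y_h$. Also $\|f_1f_2\|_h\ls\mathfrak m^{-1}\|f_1\|_h\|f_2\|_h$.

\begin{lem}\label{emb}
For $f\in H^1(\Omega)$ we have $\mathfrak m\|f\|_{L^\infty}\ls|f|_h+h|\p_1f|_h+h^2|\nabla f|_h$.
\end{lem}
\begin{proof}
Use the variables $(x_1/h,y/h^2)$. The function $d/h^2$ then has bounded Hessian, and its gradient has length at least $1$ near the boundary. So the rescaled domain satisfies a uniform cone condition. If the right-hand side is $1$, the rescaled $f$ and $\nabla f$ have $L^2$ norm $\ls h^{-5/2}w_h(h^2)t^\beta=\mathfrak m^{-1}t^\beta$ on balls of radius $t\le1$. Since $\beta>\frac12$, Morrey's lemma applies.
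\end{proof}

Let $\mathcal C$ be the class of classical pseudodifferential operators of order $0$, with compactly supported kernel, whose principal symbol satisfies $c(x,\xi)=c(x,-\xi)$ near $\{(x,n(x)):x\in\p\Omega\}$. It is closed under adjoints and under commutators with $\p_j$. Its elements act on zero extensions, and the result is restricted to $\Omega$.

\begin{lem}\label{ops}
Operators in $\mathcal C$ are bounded on $\mathcal Y_h$ and on $\mathcal X_h$, uniformly in $h$. There is an operator $\B$ of order $-1$ which preserves $C_c^\infty(\Omega)$, satisfies $\p_j\B,\ \B\p_j\in\mathcal C$, and solves $\dv\B f=f$ whenever $\int f=0$.
\end{lem}
\begin{proof}
An operator $P$ of order $0$ has kernel $O(|x-x'|^{-3})$ off the diagonal. If $f$ is supported in $\Pi_{2R}\setminus\Pi_R$ and $r\le R/2$, this gives $\|Pf\|_{L^2(\Pi_r)}\ls(r/R)\|f\|_{L^2}$. Since $\beta<1$, $P$ is bounded on $\mathcal Y_h$. The same applies to $[Z,P]$, and $Z$ commutes with extension by zero.

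For $P\in\mathcal C$ and $x$ near $\p\Omega$, the symbol $c(x,\xi)-c(x,n(x))$ vanishes when $\xi$ is parallel to $n(x)$. Hence $P=c_0(x)+\sum P_iZ_i+P_0$, with $P_i$ and $P_0$ of order $-1$. Lemma \ref{emb}, applied to $P_iZ_if$ and $P_0f$, gives the $L^\infty$ bound.

Take a fine partition $\sum\chi_j=1$ on $\bar\Omega$. Choose smooth probability densities $\varphi_j$ supported on short vectors, which point strictly inward on $\p\Omega\cap\operatorname{supp}\chi_j$. Put
\[
\B_0f=\sum_j\int\varphi_j(z)\,z\int_0^1(\chi_jf)(x-tz)\,dt\,dz,\qquad\text{so that}\quad\dv\B_0f=f-\sum_j\varphi_j*(\chi_jf).
\]
The last sum is smooth and supported in a fixed compact subset of $\Omega$. Applying Bogovskii's operator \cite{CM} to it, and adding the result to $\B_0f$, defines $\B$. The added term is smoothing.

The principal symbol is $\sum\chi_j(x)\int_0^\infty\widehat{z\varphi_j}(t\xi)\,dt$. The corresponding integral over $t\in\R$ vanishes when $\operatorname{supp}\varphi_j$ misses $\xi^\perp$. So the symbol is odd near the normal directions, as required.
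\end{proof}

\subsection{Resolvent estimates}

\begin{pro}\label{res}
Assume {\rm(a)}, or {\rm(b)} with $C_*$ large. Let $v\in V$ satisfy, for all $w\in V$,
\begin{equation}\label{req}
\int\lambda\nabla v:\nabla\bar w+\p_1v\cdot\p_1\bar w-Kv\cdot\bar w=\int F_0\cdot\bar w+F_1\cdot\p_1\bar w+\Lambda F_2:\nabla\bar w .
\end{equation}
\begin{itemize}
\item[(1)] If $|\arg\lambda|\le3\pi/4$ and $h\le\Lambda_1$, then
\[
\|v\|_h+\|\nabla_\Lambda v\|_h\ls\mathcal M:=h^{-\delta}\big(|F_0|_h+\|F_1\|_h+\|F_2\|_h\big).
\]
\item[(2)] Add $\lambda^2\int\rho v\cdot\bar w$ on the left of \eqref{req} and $\lambda\int F_3\cdot\bar w$ on the right. There is $\theta_0\in(0,\pi/4)$ such that $\|(v,\lambda v,\nabla_\Lambda v)\|_{L^2}\ls\sum\|F_i\|_{L^2}$ for $|\arg\lambda|\le\pi/2+\theta_0$.
\end{itemize}
\end{pro}
\begin{proof}
\emph{Step 1: the norm $|\cdot|_h$.} Let $|F|_h\le1$. Given $\Pi_r$, split $F$ into its parts in $\Pi_r$, in the shells $\Pi_{2R}\setminus\Pi_R$ with $R=2^jr\le\frac12$, and in the rest of $\Omega$. When $K=\kappa e_1\otimes e_1$, the response to a shell has energy norm $\ls w_h(R)$ and is a solution in $\Pi_R$. Since $\alpha<\alpha_0$, Theorem \ref{tube}(1) gives
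\begin{equation}\label{coarse}
\|\nabla_\Lambda v\|_{L^2(\Pi_r)}\ls r^\alpha\qquad\text{for }\Lambda_1\le r\le1 .
\end{equation}
This uses the bound on $F$ only for radii at least $\Lambda_1$. In case (b) we move $Kv$ into $F_0$. Since $\|v\|_{L^2(\Pi_r)}\ls\|\p_1v\|_{L^2(\Pi_r)}$, this term is absorbed when $C_*(\Omega,e)$ is large. So \eqref{coarse} holds in both cases.

Sobolev's inequality in $y$, on discs of radius $\Lambda_1$, now gives $|v|_h\ls1$. We may therefore regard $Kv$ as part of $F_0$, and repeat the splitting with $\kappa=0$ for every $r$. This time we use both parts of Theorem \ref{tube}, with $\sigma=\delta$. At every scale the decay exponent, $\alpha_0$ or $1-\delta/2$, exceeds that of $w_h$. We conclude that
\begin{equation}\label{mor}
|v|_h+|\nabla_\Lambda v|_h\ls h^{-\delta/2}|F|_h .
\end{equation}

\emph{Step 2: tangential derivatives.} The flow of $Z$ preserves $V$. By difference quotients, $[Z,v]=Z\cdot\nabla v-v\cdot\nabla Z$ belongs to $V$. Test \eqref{req} with $[Z,w]$ and integrate by parts. The commutators are of the types
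\[
O(\nabla v,v)\,\p_1\bar w,\qquad\p_1v\,O(\nabla w,w),\qquad\lambda\,O(\nabla v,v)\,O(\nabla w,w),\qquad O(v)\bar w .
\]
An undifferentiated $w$ can be replaced by $\p_1w$ after integrating its coefficient in $x_1$. Hence $[Z,v]$ solves \eqref{req} with data whose $\mathcal Y_h$ norm is $\ls|Z(F_1,F_2)|_h+\Lambda_1^{-1}(|F|_h+|\nabla_\Lambda v|_h)$. By \eqref{mor}, $h|Z\nabla_\Lambda v|_h\ls\mathcal M$.

\emph{Step 3: the supremum.} Away from $\p\Omega$, Step 2 and Lemma \ref{emb} suffice. Near $\p\Omega$ let a subscript $\tau$ denote the tangential part of a vector. Put
\[
S=\lambda\nabla v+(\p_1v-F_1)\otimes e_1-\Lambda F_2,\qquad\varrho=(\Lambda^2+n_1^2)^{1/2},\qquad Z_1=\p_1-n_1\p_n .
\]
We have $\dv S+F_0+Kv=\nabla q$, with $q=(\nabla\B)^*S-\B^*(F_0+Kv)$. So $h|ZS|_h+h|Zq|_h\ls\Lambda_+\mathcal M$, where $\Lambda_+=\max(\Lambda,1)$. The tangential part of the equation then gives $h|\p_n(Sn)_\tau|_h\ls\Lambda_+\mathcal M$. Consider
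\[
f_1=\varrho^{-1}(Sn)_\tau,\qquad f_2=\Lambda\varrho^{-1}Z_1v,\qquad f_3=\Lambda Zv,\qquad f_4=n\cdot\p_1v .
\]
All satisfy $|f_i|_h\ls\mathcal M$. We check the other two terms in Lemma \ref{emb}, using $|\nabla\varrho|\ls1$ and $\varrho\ge\Lambda\ge h$.
\begin{itemize}
\item For $f_1$, we have $h|Zf_1|_h+h|\Lambda_+^{-1}\varrho\,\p_nf_1|_h\ls\mathcal M$. This suffices, since $\varrho/\Lambda_+\ge\max(|n_1|,h)$.
\item For $f_2$ and $f_3$, the bounds follow directly from Step 2.
\item For $f_4$, the relation $\dv\p_1v=0$ gives $h|\nabla f_4|_h\ls\mathcal M$.
\end{itemize}
Thus $\mathfrak m\|f_i\|_{L^\infty}\ls\mathcal M$. Now $|\lambda+n_1^2|\approx\varrho^2$, $n\cdot\p_nv=O(Zv)$, and
\[
(\lambda+n_1^2)\p_nv=Sn-n_1Z_1v+n_1F_1+\Lambda F_2n .
\]
This bounds $\Lambda\nabla v$. Where $|n_1|\le\Lambda$, we bound $\p_1v=n_1\p_nv+Z_1v$ by means of $f_2$. Where $|n_1|\ge\Lambda$, we use $f_4$ and the identity $n_1\p_1v=Sn-\lambda\p_nv+n_1F_1+\Lambda F_2n$. Finally $\|v\|_h\ls\|\nabla_\Lambda v\|_h$. This proves (1).

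\emph{Proof of (2).} Let $J=\int\rho|v|^2$, $a=\int|\nabla v|^2$ and $b=\int|\p_1v|^2-Kv\cdot\bar v\approx\int|\p_1v|^2$, so that $J\ls b\ls a$. With $\theta=\arg\lambda$ and $z=\lambda^2J+\lambda a+b$,
\[
e^{-i\theta}z=|\lambda|a+(|\lambda|^2J+b)\cos\theta+i(|\lambda|^2J-b)\sin\theta .
\]
For $|\theta|\le\pi/4$, the real part gives $|\lambda|^2J+|\lambda|a+b\ls|z|$. Otherwise the imaginary part gives $|\lambda|^2J+b\le2|z|+2|\lambda|\sqrt{Jb}\le2|z|+C|\lambda|a$. The real part then gives the same conclusion if $\theta_0$ is small.
\end{proof}

\subsection{Local solutions and the a priori assumption}

\begin{pro}\label{loc}
For small $\epsilon$ there is a unique solution in the class of Theorem \ref{main} on a maximal interval $[0,T_*)$, with $T_*>64$. It satisfies $\eta\in C^\infty((0,T_*);W^{2,p})$ and
\[
\|\eta\|_{C^4([1,64];W^{2,p})}+\sup_{t\le64}\|(\eta,u)\|_{W^{1,\infty}}\ls\epsilon .
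\]
If $\nabla u$ is bounded on $\Omega\times(0,T_*)$, then $T_*=\infty$.
\end{pro}
\begin{proof}
This is a standard consequence of maximal regularity \cite{Da}. That result states that, for a positive density $\rho$ which is Lipschitz in $(x,t)$, the non-slip Stokes problem $\rho w_t-\Delta w+\nabla\pi=f$, $\dv w=0$ is uniquely solvable on bounded time intervals, with
\[
\|(w_t,\nabla^2w,\nabla\pi)\|_{L^p_{t,x}}\ls\|f\|_{L^p_{t,x}}+\|w(0)\|_{W^{2,p}}.
\]
The function $\dv u=\dv((I-\A^{\rm T})u)$ vanishes on $\p\Omega$, and it is removed by $\B$. Since $W^{1,p}$ is an algebra, the nonlinear terms are smooth maps on the maximal regularity class. The term $\p_1^2\eta+K\eta$ is a Volterra perturbation. The implicit function theorem now gives the solution on $[0,65]$.

The function $u(ct)$ solves a problem which depends smoothly on $c$ near $1$. This gives the bounds on $(t\p_t)^ju$, as in \cite{An}. The same argument applies on a short interval after any later time, in Lagrangian coordinates based at that time. The length of the interval depends only on the norms of $(\rho,M)$ in $W^{1,p}$ and of $v$ in $W^{2-2/p,p}$.

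If $\nabla u$ is bounded and $T_*<\infty$, then $M$ is bounded and the Eulerian density is Lipschitz. Moreover $\frac d{dt}\|\nabla M\|_{L^p}\ls\|\nabla M\|_{L^p}+\|\nabla^2v\|_{L^p}$. Maximal regularity for \eqref{mhd} and Gronwall's inequality bound all these norms up to $T_*$, which is a contradiction.
\end{proof}

For $4\le T<T_*$ put $h=T^{-1/2}$. Let $[f]_{s,B}$ be the norm of $t\mapsto f(Tt)$ in the H\"older space $C^s([\frac14,1];B)$, and set
\[
\langle f\rangle_s=[f]_{s,\mathcal X_h}+[f]_{s+3/2,L^2}\quad(s=\tfrac34,\tfrac54,\tfrac74),\qquad
\langle f\rangle_*=[f]_{5/4,\mathcal Y_h}+T[f]_{7/4,L^2}.
\]
Paraproducts in $t$ give $[f_1f_2]_{s,L^2}\ls\|f_1\|_{L^\infty}[f_2]_{s,L^2}+\|f_2\|_{L^\infty}[f_1]_{s,L^2}$. Therefore
\begin{equation}\label{alg}
\langle f_1f_2\rangle_s\ls\mathfrak m^{-1}\langle f_1\rangle_s\langle f_2\rangle_s ,
\end{equation}
with the usual extension to smooth compositions. Operators in $\mathcal C$ are bounded in all these norms.

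Write $D\eta=(\eta,\p_1\eta)$. For $T_1<T_*$ define
\[
\mathcal E=\epsilon+\sup_{4\le T\le T_1}h^{\delta-2}\big(\langle D\eta\rangle_{5/4}+h\langle\nabla\eta\rangle_{7/4}+[u]_{11/4,L^2}\big).
\]
Let $\mathcal E_2$ be the same quantity with only the $L^2$-valued norms kept. We assume that $\mathcal E$ is small, and we shall prove
\begin{equation}\label{goal}
\mathcal E\le C\epsilon+C\mathcal E^2 .
\end{equation}

Put $\fb=\mathcal Eh^{2-\delta}$ and $\fe=\mathcal Eh^{6\delta}$, so that $\fe=\fb/(h\mathfrak m)$ and $\fe\fb=\mathcal E^2h^{2+5\delta}$. By definition,
\begin{equation}\label{list}
\begin{gathered}
\|\nabla\eta\|_{L^\infty}+h^{-1}\|D\eta\|_{L^\infty}+h^{-2}\|\nabla u\|_{L^\infty}\ls\fe,\\
|Z\nabla u|_h+h|Z\p_1\eta|_h+h^2|Z\nabla\eta|_h+h^{-1}|Z\p_1u|_h\ls\fb,\\
h^{-1}\langle\nabla u\rangle_{3/4}+\langle u_t\rangle_*\ls\fb,\qquad[u_t]_{5/4,\mathcal Y_h}\ls[u_t]_{5/4,H^1}\ls\mathcal E_2h^{5-\delta}.
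\end{gathered}
\end{equation}
Below, $a$ denotes a polynomial in $\nabla\eta$ without constant term. Multiplication by $a$ has norm $\ls\fe$ for $\langle\cdot\rangle_s$ and for $\langle\cdot\rangle_*$.

\subsection{Nonlinear estimates}

The pressure has the size of $\p_1\eta$, which exceeds that of $\nabla u$ by a factor $h^{-1}$. The next lemma shows that its large part is a derivative along the field.

\begin{lem}\label{pres}
Up to a function of $t$, we have $q=Q_*+Q_0+\p_1Q_1+Q_2$, with
\[
\langle\nabla Q_*\rangle_*+\langle(\nabla Q_0,\nabla Q_1)\rangle_{5/4}+h^{-1}\langle Q_2\rangle_{3/4}\ls\fb .
\]
\end{lem}
\begin{proof}
Let $w\in C_c^\infty(\Omega)$. Since $\A$ is a cofactor matrix, $(\A-I):\nabla w=\dv((\A-I)^{\rm T}w)$ and $\p_1\A:\nabla w=\dv(\epsilon_{ijk}\,\p_1\eta_j\,\nabla\zeta_k\times\nabla w_i)$. So for any $\tilde q$ of the stated form,
\begin{equation}\label{pid}
-\int\tilde q\,(\A-I):\nabla w=\int(\A-I)\nabla(Q_*+Q_0)\cdot w-(\A-I)\nabla Q_1\cdot\p_1w+R:\nabla w .
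\end{equation}
Here $R+(\A-I)Q_2$ is trilinear in $(\nabla\zeta,\p_1\eta,\nabla Q_1)$. Put
\[
\begin{aligned}
\Sigma_*&=\rho u_t+(\A-I)\nabla Q_*,&\Sigma_0&=-G(\eta)+(\A-I)\nabla Q_0,\\
\Sigma_1&=\p_1\eta-(\A-I)\nabla Q_1,&\Sigma_2&=\nabla u\,\A^{\rm T}\A+R,
\end{aligned}
\]
and consider the linear system
\[
Q_*=\B^*\Sigma_*,\qquad Q_1=-\B^*\Sigma_1,\qquad Q_0=\B^*\Sigma_0+[\p_1,\B]^*\Sigma_1,\qquad Q_2=(\nabla\B)^*\Sigma_2 .
\]
It is triangular, and it is solved by Neumann series. Lemma \ref{ops}, \eqref{alg} and \eqref{list} give the stated bounds.

For $f\in C_c^\infty(\Omega)$ with mean zero, put $w=\B f$. By construction,
\[
\int\tilde qf=\int(\Sigma_*+\Sigma_0)\cdot w+\Sigma_1\cdot\p_1w+\Sigma_2:\nabla w.
\]
Test \eqref{eq} with $w$ and use \eqref{pid}. We get $\int(q-\tilde q)f=-\int(q-\tilde q)(\A-I):\nabla\B f$. Since $\A-I$ is small, $q-\tilde q$ is constant in $x$.
\end{proof}

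Let $\eta^c=\B\dv\eta$ and $\tilde\eta=\eta-\eta^c\in V$. The constraint $\det\nabla\zeta=1$ and Piola's identity give, in $\R^3$,
\[
\dv\eta=a\nabla\eta=\dv(a\eta),\qquad\dv(\A^{\rm T}\p_1\eta)=\dv(\A^{\rm T}u)=0 .
\]
Hence $\nabla\eta^c$, $D\eta^c$ and $\eta^c_t$ are obtained by applying operators in $\mathcal C$ to $a\nabla\eta$, $aD\eta$ and $au$ respectively. Therefore
\begin{equation}\label{cor}
\langle D\eta^c\rangle_{5/4}+h\langle\nabla\eta^c\rangle_{7/4}+[\eta^c_t]_{11/4,L^2}\ls\fe\fb .
\end{equation}
Equation \eqref{eq} now reads
\begin{equation}\label{flat}
\begin{gathered}
\rho u_t-\Delta\tilde\eta_t-\p_1^2\tilde\eta-K\tilde\eta+\nabla q=\mathcal F,\\
\mathcal F=(\Delta_\A-\Delta)u+\Delta\eta^c_t+(\nabla-\nabla_\A)q+\p_1^2\eta^c+G(\eta)-K\tilde\eta .
\end{gathered}
\end{equation}
By Lemma \ref{pres}, \eqref{pid} and \eqref{cor},
\begin{equation}\label{near}
\mathcal F=F_*+F_0+\p_1F_1+\dv F_2,\qquad\langle F_*\rangle_*+\langle(F_0,F_1)\rangle_{5/4}+h^{-1}\langle F_2\rangle_{3/4}\ls\fe\fb .
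\end{equation}

The effect of a general force $\dv F_2$ does not decay at much later times at any useful rate. We therefore need a second representation of $\mathcal F$. At time $t$, with $h=t^{-1/2}$, define
\[
\|f\|_{\mathcal N_h}=\inf\{|f_0|_h+\|f_1\|_h:\ f=f_0+\p_1f_1\text{ in }\Omega\}.
\]

\begin{lem}\label{far}
For $4\le t\le T_1$, modulo the gradient of an $L^2$ function, $\|\mathcal F(t)\|_{\mathcal N_h}\ls\fe\fb$.
\end{lem}
\begin{proof}
Only the first three terms of $\mathcal F$ need an argument. We write $O(\fb)$ for terms whose $\mathcal Y_h$ norm is $\ls\fb$, and $\mathfrak s$ for smooth functions of $(x,Z\eta)$.

From $\psi\,\p_1f_1=\p_1(\psi f_1)-f_1\p_1\psi$ we see that multiplication by $\psi$ has norm $\ls\mathfrak m^{-1}(\|\psi\|_h+|\p_1\psi|_h)$ on $\mathcal N_h$. By \eqref{list}, the multipliers $\mathfrak s$, $Z\eta$ and $Zu$ have norms $\ls1$, $\fe$ and $h^2\fe$ respectively.

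Near $\p\Omega$ let $(\tau_1,\tau_2,n)$ be a local positive orthonormal frame. Then
\begin{equation}\label{null}
N:=\A n=\p_{\tau_1}\zeta\times\p_{\tau_2}\zeta,\qquad\A\tau_1=\p_{\tau_2}\zeta\times\p_n\zeta,\qquad\A\tau_2=\p_n\zeta\times\p_{\tau_1}\zeta .
\end{equation}
So $N$ is of type $\mathfrak s$, and each $\A\tau_i$ is affine in $\p_n\eta$.

\emph{Step 1.} We claim that
\begin{equation}\label{gam}
\nabla_\A q=\p_1\Gamma+O(\fb),\qquad\|\Gamma\|_h+h|\nabla\Gamma|_h\ls\fb .
\end{equation}
By \eqref{list}, expressions of this form are stable under multiplication by $\mathfrak s$, so the claim is local. Away from $\p\Omega$ it follows from \eqref{eq}, with $\Gamma=\p_1\eta$. Near $\p\Omega$ it suffices to check the components along $\p_{\tau_i}\zeta$ and $N$, since the dual frame is of type $\mathfrak s$.

By Lemma \ref{pres}, $\p_{\tau_i}\zeta\cdot\nabla_\A q=\p_{\tau_i}q=\p_1(\p_{\tau_i}Q_1)+O(\fb)$, which has the required form. For the remaining component, note that
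\[
N\cdot\Delta_\A u=-n\cdot\curl\big((\nabla\zeta)^{\rm T}\curl_\A u\big)=O(\fb),
\]
because $n\cdot\curl$ is a tangential operator. So \eqref{eq} gives $N\cdot\nabla_\A q=\p_1(N\cdot\p_1\eta)+O(\fb)$. Finally $N\cdot\p_1\eta$ is the normal component of the divergence-free field $\A^{\rm T}\p_1\eta$. Its full gradient is therefore controlled by tangential derivatives of this field, and is $O(\fb/h)$. This proves \eqref{gam}.

\emph{Step 2.} The $j$-th component of $(\nabla-\nabla_\A)q$ is $\p_j\eta\cdot\nabla_\A q$, and
\[
\p_j\eta\cdot\p_1\Gamma=\p_1(\p_j\eta\cdot\Gamma)-\p_j(\p_1\eta\cdot\Gamma)+\p_1\eta\cdot\p_j\Gamma .
\]
The middle term is a gradient. The other two have $\mathcal N_h$ norm $\ls\fe\fb$.

\emph{Step 3.} By \eqref{null} and \eqref{list}, both $(\Delta_\A-\Delta)u$ and $\nabla\dv u=-\nabla((\A-I):\nabla u)$ are sums of terms
\begin{equation}\label{visc}
\mathfrak s\,Z\eta\,\p_n^2u,\qquad\mathfrak s\,Zu\,\p_n^2\eta,\qquad O(\fe\fb).
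\end{equation}
By \eqref{eq} and \eqref{gam}, $\|\Delta_\A u\|_{\mathcal N_h}\ls\fb$. Also $\p_n^2u=\Delta u+O(\fb)$. Absorbing the first term of \eqref{visc}, we obtain
\[
\|\p_n^2u\|_{\mathcal N_h}\ls\fb+h^2\fe\|\p_n^2\eta\|_{\mathcal N_h}.
\]
The norm of $\mathcal N_h$ decreases as $t$ grows, and $h^2\fe$ is integrable in $t$. Gronwall's inequality, started at $t=4$, gives $\|\p_n^2\eta\|_{\mathcal N_h}\ls\mathcal Et^{\delta/2}=h^{-2}\fb$. Hence $\|\p_n^2u\|_{\mathcal N_h}\ls\fb$, and all terms in \eqref{visc} have norm $\ls\fe\fb$.

It remains to treat $\Delta\eta^c_t=\Delta\B\dv u$. The functions $\dv u$, $Z\eta$ and $Zu$ vanish on $\p\Omega$. So the representation $\nabla\dv u=f_0+\p_1f_1$ just obtained holds in $\R^3$ for the zero extensions. Now $\Delta\B\dv u=P\nabla\dv u+P'\dv u$, with $P\in\mathcal C$ and $P'$ of order $0$. Since $P\p_1f_1=\p_1Pf_1+[P,\p_1]f_1$, Lemma \ref{ops} completes the proof.
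\end{proof}

\subsection{End of the proof}

For $T\le64$, the quantities in $\mathcal E$ are $O(\epsilon)$ by Proposition \ref{loc}. Let $64\le T\le T_1$. Take $\chi(t)$ smooth, with $\chi=0$ for $t\le1$ and $\chi=1$ for $t\ge2$. By \eqref{flat}, the field $\xi=\chi\tilde\eta$ has zero initial data and solves both
\begin{align}
\rho\xi_{tt}-\Delta\xi_t-\p_1^2\xi-K\xi+\nabla\pi&=\chi(\mathcal F-\rho\eta^c_{tt})+f',\label{eA}\\
-\Delta\xi_t-\p_1^2\xi-K\xi+\nabla\pi&=\chi(\mathcal F-\rho u_t)+f''.\label{eB}
\end{align}
Here $f'$ and $f''$ are supported in $[1,2]$. On $[1,4]$ both right-hand sides are $O(\epsilon)$ in $L^p$.

The Laplace transforms of \eqref{eA} and \eqref{eB} are the problems of Proposition \ref{res}(2) and (1). Let $R(\lambda)$ denote either solution operator; it is holomorphic in $\lambda$. We use \eqref{eA} for the $L^2$-valued norms, and \eqref{eB} for the $\mathcal X_h$-valued norms. With a cut-off in $t/T$, split each right-hand side into an early part supported in $[1,T/8]$ and a late part supported in $[T/16,T]$.

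\emph{The early part.} Its contribution on $[T/4,T]$ is $\int\mathcal K(t-t')f(t')\,dt'$, where
\[
\mathcal K(t)=\frac1{2\pi i}\int e^{\lambda t}R(\lambda)\,d\lambda .
\]
The contour consists of an arc of $|\lambda|=1/T$ and the rays $\arg\lambda=\pm(\pi/2+\theta_0)$. For $t\approx T$, Proposition \ref{res} gives
\[
T^k\|\p_t^k(D\mathcal K,\,h\nabla\mathcal K)f\|_h\ls h^{2-\delta}\|f\|_{\mathcal N_h}\qquad(k\le4)
\]
for \eqref{eB}. For \eqref{eA} it gives the same bound in $L^2$, also for $\p_t\mathcal K$ and for $f\in L^2$.

The norm of $\mathcal N_h$ is dominated by the corresponding norm at any earlier time, and $\fe\fb=\mathcal E^2t^{-1-5\delta/2}$ is integrable. By Lemma \ref{far}, \eqref{cor} and \eqref{list}, the contribution is $\ls h^{2-\delta}(\epsilon+\mathcal E^2)$ for \eqref{eA}. It is $\ls h^{2-\delta}(\epsilon+\mathcal E^2+\mathcal E_2)$ for \eqref{eB}.

\emph{The late part.} We use \eqref{near} on $[T/16,T/4]$ and on $[T/4,T]$. Extend each term to $[T,2T]$ by higher-order reflection, and cut it off. By causality, this does not change the solution for $t\le T$.

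On the line $\lambda=(1+i\tau)/T$ we have $\Lambda=h\langle\tau\rangle^{1/2}$. By Cauchy's formula, the bounds of Proposition \ref{res} also hold for $\langle\tau\rangle^k\p_\tau^kR$. An operator-valued multiplier whose $k$-th derivative is $O(\langle\tau\rangle^{-s'-k})$ for $k\le2$ maps $C^s(\R;B_1)$ to $C^{s+s'}(\R;B_2)$. This holds for arbitrary Banach spaces and positive non-integer $s$, $s+s'$ \cite{Am}.

Thus $D\xi$ has the time regularity of $F_0$ and $F_1$, and half a derivative more than $h^{-1}F_2$. The field $h\nabla\xi$ has half a derivative more than $D\xi$. In \eqref{eA}, $\xi_t$ is estimated like $D\xi$, and $F_*-\rho\eta^c_{tt}$ is treated as $\lambda F_3$; this gains one derivative at the cost of a factor $T$. In \eqref{eB}, $F_*-\rho u_t$ is treated as part of $F_0$.

These are exactly the norms in \eqref{near}, \eqref{cor} and \eqref{list}. The contribution is $\ls\fe\fb$ for \eqref{eA}, and $\ls h^{-\delta}(\fe\fb+\mathcal E_2h^{5-\delta})$ for \eqref{eB}.

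\emph{Conclusion.} Adding \eqref{cor}, we obtain first $\mathcal E_2\ls\epsilon+\mathcal E^2$, and then \eqref{goal}. The quantity $\mathcal E$ is continuous in $T_1$, and is $O(\epsilon)$ for $T_1=64$. So $\mathcal E\le C\epsilon$ for all $T_1<T_*$, if $\epsilon_0$ is small. The first line of \eqref{list} and Proposition \ref{loc} give \eqref{decay}, with $\vartheta=3\delta$. In particular $\nabla u$ is bounded, and so $T_*=\infty$. \qed

\section{An additional result}\label{s5}

We return to the original coordinates. Below the critical number, the linearized problem has a growing mode \cite{JJ15}. The following observation shows that the nonlinear conclusion fails there too. It is a form of the potential energy principle discussed in \cite{JJ19}.

\begin{pro}\label{sharp}
If $|m|<m_{\rm C}^e$, there are arbitrarily small smooth data for which \eqref{lag} has no global solution satisfying \eqref{decay}.
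\end{pro}
\begin{proof}
Multiplying \eqref{lag} by $u$ shows that
\[
\int\Big(\frac12\bar\rho|u|^2+\frac{\lambda_0m^2}2|\p_e\eta|^2-g\int_0^{\eta_3}\big(\bar\rho(x_3+s)-\bar\rho(x_3)\big)ds\Big)dx
\]
does not increase in time. By density, there is a real divergence-free $w\in C_c^\infty(\Omega)$ with $\lambda_0m^2\int|\p_ew|^2<g\int\bar\rho'w_3^2$. Let $x+\eta_0$ be the flow of $w$ at a small time, and let $u_0=0$. The initial energy is then negative. But \eqref{decay} would force the energy to tend to zero.
\end{proof}

Together with Theorem \ref{main}(a), this shows that $m_{\rm C}^{e_3}$ is the exact threshold for nonlinear asymptotic stability under a vertical field, in every smooth bounded domain.

\begin{thebibliography}{99}\small
\bibitem{AZ} H. Abidi, P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, Comm. Pure Appl. Math. 70 (2017).
\bibitem{Al} T. Alboussi\`ere, A geostrophic-like model for large-Hartmann-number flows, J. Fluid Mech. 521 (2004).
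\bibitem{Am} H. Amann, Operator-valued Fourier multipliers, vector-valued Besov spaces, and applications, Math. Nachr. 186 (1997).
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh A 115 (1990).
\bibitem{CHZ} Y. Cai, B. Han, N. Zhao, Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field, arXiv:2606.29160.
\bibitem{Ch} S. Chandrasekhar, Hydrodynamic and Hydromagnetic Stability, Oxford, 1961.
\bibitem{CN} J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013).
\bibitem{Che} J.-Y. Chemin, Perfect Incompressible Fluids, Oxford, 1998.
\bibitem{CM} M. Costabel, A. McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, Math. Z. 265 (2010).
\bibitem{Da} R. Danchin, Density-dependent incompressible fluids in bounded domains, J. Math. Fluid Mech. 8 (2006).
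\bibitem{Ge} P. G\'erard, Microlocal defect measures, Comm. Partial Differential Equations 16 (1991).
\bibitem{JJ15} F. Jiang, S. Jiang, On linear instability and stability of the Rayleigh--Taylor problem in magnetohydrodynamics, J. Math. Fluid Mech. 17 (2015); arXiv:1504.06912.
\bibitem{JJ18} F. Jiang, S. Jiang, On the stabilizing effect of the magnetic fields in the magnetic Rayleigh--Taylor problem, SIAM J. Math. Anal. 50 (2018).
\bibitem{JJ19} F. Jiang, S. Jiang, On magnetic inhibition theory in non-resistive magnetohydrodynamic fluids, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{JJZ} F. Jiang, S. Jiang, Y. Zhao, On inhibition of Rayleigh--Taylor instability by a horizontal magnetic field in non-resistive MHD fluids: the viscous case, arXiv:2202.13731.
\bibitem{KS} M. Kruskal, M. Schwarzschild, Some instabilities of a completely ionized plasma, Proc. Roy. Soc. London A 223 (1954).
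\bibitem{LXZ} F. Lin, L. Xu, P. Zhang, Global small solutions of 2-D incompressible MHD system, J. Differential Equations 259 (2015).
\bibitem{PZZ} R. Pan, Y. Zhou, Y. Zhu, Global classical solutions of three dimensional viscous MHD system without magnetic diffusion on periodic boxes, Arch. Ration. Mech. Anal. 227 (2018).
\bibitem{RXZ} X. Ren, Z. Xiang, Z. Zhang, Global well-posedness for the 2D MHD equations without magnetic diffusion in a strip domain, Nonlinearity 29 (2016).
\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, J. Funct. Anal. 152 (1998).
\bibitem{TW} Z. Tan, Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, SIAM J. Math. Anal. 50 (2018).
\bibitem{W} Y. Wang, Sharp nonlinear stability criterion of viscous non-resistive MHD internal waves in 3D, Arch. Ration. Mech. Anal. 231 (2019).
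\bibitem{Yo} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).
\bibitem{Zh} Y. Zhao, Global well-posedness for 3D incompressible magneto-micropolar fluids without resistivity and spin viscosity in strip domains, arXiv:2605.21927.
\end{thebibliography}
\end{document}
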